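\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{center}
\textbf{\large PERSISTENCE AND DESTRUCTION OF LAGRANGIAN TORI\\ IN THE THERMODYNAMIC LIMIT}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
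{\sc Abstract.} For a lattice of $d$ oscillators with analytic short range interactions of size $\eps$, we prove a KAM theorem whose smallness condition does not depend on $d$. The tori fill at least a fraction $\exp(-\eps^\alpha d)$ of the phase space for any $\alpha<1/2$, and the exponent $1/2$ is optimal. Without the short range assumption, an analytic perturbation exponentially small in $d$ can destroy all Lagrangian tori. As an application, the ergodic hypothesis fails for the infinite lattice of coupled rotators.
\end{quote}

\tableofcontents

\section{Introduction}

KAM theory asserts that most invariant tori of a non-degenerate integrable Hamiltonian system survive a small perturbation. Converse KAM theory asks how small the perturbation has to be, and its answers depend strongly on the number $d$ of degrees of freedom. A set of tori of positive measure persists under perturbations which are small in $C^r$ with $r>2d$ (see \cite{Bo}), whereas a torus with a prescribed rotation vector can be destroyed if $r<2d$ (\cite{CW,W2}). Herman \cite{H2} destroyed all Lagrangian tori at once with $r<d+1$. Wang \cite{W1}, whose paper is our starting point, did so by analytic perturbations with $r<d$. These results suggest that tori become ever more fragile as $d$ grows, and that none is left in a system of macroscopic size.

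The known KAM theorems leave room for this possibility, even for analytic perturbations. The classical proofs require a perturbation smaller than a negative power of $d!$. For chains with short range interactions, Wayne \cite{Wy} relaxed this in 1984 to a negative power of $d$. On infinite lattices, invariant tori have been constructed when the system degenerates at infinity: the amplitudes or the masses decay (\cite{FSW,P,DFP}), the frequencies grow (\cite{CP}), or the excited sites are more and more sparse (\cite{FLS}). To our knowledge, no earlier result covers the situation of statistical mechanics, where the coupling and the energy per site are fixed and $d\to\infty$. There, numerical and heuristic studies (\cite{FMV,Ba}) indicate that the measure of the regular motions decays exponentially with $d$.

We are thus led to the following questions:
\begin{itemize}
\item in a fixed analytic norm, how large must a perturbation be in order to destroy all Lagrangian tori, as $d\to\infty$?
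\item does this critical size tend to zero when the interactions have short range?
\item if it does not, how much of the phase space do the tori fill?
\end{itemize}

Let $\T=\R/2\pi\Z$ and fix $\nu\in\N$. Let $\Lambda$ be a connected graph with $d\ge2$ vertices in which every ball of radius $r$ has at most $(2r+1)^\nu$ vertices. Boxes in $\Z^\nu$, with free or periodic boundary, are examples. Let $J$ be a compact interval, and let $h$ be real analytic near $J$ with $h''\neq0$ on $J$. We consider
\begin{equation}\label{ham}
H=H_0+f,\qquad H_0(p)=\sum_{x\in\Lambda}h(p_x),\qquad f=\sum_A f_A,
\end{equation}
on $\T^\Lambda\times J^\Lambda$. Here $A$ runs over the non-empty connected subsets of $\Lambda$, and $f_A$ is a real function of $(q_x,p_x)_{x\in A}$. For a fixed $\sigma>0$, each $f_A$ is assumed holomorphic and bounded for $|\mathrm{Im}\,q_x|<\sigma$, $\dist(p_x,J)<\sigma$. With suprema taken over these domains, we put
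\[
|f|_\kappa=\max_A e^{\kappa|A|}\sup|f_A|.
\]
A \emph{Lagrangian torus} is an invariant graph $\{p=c+\nabla S(q)\}$ with $c\in\R^\Lambda$ and $S\in C^{1,1}(\T^\Lambda)$. It is a \emph{KAM torus} if it is analytic and the flow on it is analytically conjugate to a Diophantine linear flow.

\begin{Theorem}\label{T1}
Given $\nu,J,h,\sigma$ and $0<\alpha<\frac12$, there exist $\kappa,\eps_0>0$, independent of $\Lambda$ and $d$, with the following property. If $|f|_\kappa\le\eps\le\eps_0$, then the KAM tori of $H$ contained in $\T^\Lambda\times J^\Lambda$ fill at least a fraction $\exp(-\eps^\alpha d)$ of its volume.
\end{Theorem}

For interactions of finite range, the value of $\kappa$ only changes $\eps$ by a constant factor. So the theorem applies to the lattice of coupled rotators
\begin{equation}\label{rot}
H=\frac12\sum_x p_x^2-\eps\sum_{\text{edges }\{x,y\}}\cos(q_x-q_y),
\end{equation}
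and, in action-angle variables, to weakly coupled anharmonic oscillators. The next two theorems show that $\kappa$ cannot be taken small and that $\alpha$ cannot exceed $\frac12$.

\begin{Theorem}\label{T2}
Given $J$ and $\sigma$, let $\kappa_*=\frac12e^{-2\sigma-1}$. For every large $d$ there exists a real trigonometric polynomial $V$ on $\T^d$, with $|V|\le e^{-\kappa_*d}$ for $|\mathrm{Im}\,q_x|\le\sigma$, such that $\frac12\sum p_x^2+V(q)$ has no Lagrangian torus contained in $\T^d\times J^d$.
\end{Theorem}

\begin{Theorem}\label{T3}
Given $\nu$ and $J$, there exist $c,\eps_1>0$ such that for $0<\eps\le\eps_1$ and every $\Lambda$, the Lagrangian tori of \eqref{rot} fill at most a fraction $\exp(-c\sqrt\eps\,d)$ of $\T^\Lambda\times J^\Lambda$.
\end{Theorem}

For the rotators the fraction is therefore $\exp(-\eps^{1/2+o(1)}d)$, where $o(1)\to0$ as $\eps\to0$, uniformly in $d$. An arbitrary analytic perturbation is the case of \eqref{ham} with the single term $A=\Lambda$. Hence for $h(p)=p^2/2$ we obtain Table 1, in which ``most'' means that the remaining tori fill less than half of the volume. The upper bound in the last entry is elementary: one term $\eps\cos q_x$ with $4\eps>\max_Jp^2$ leaves no invariant graph in $\T^\Lambda\times J^\Lambda$.

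\begin{table}[ht]
\centering
\begin{tabular}{c|c|c}
 & general analytic & nearest neighbour analytic\\ \hline
Destruction of most tori & between $e^{-Cd}$ and $e^{-cd}$ & $d^{-2+o(1)}$\\ \hline
Destruction of all tori & between $e^{-Cd}$ and $e^{-cd}$ & between $c$ and $C$\\ \hline
\end{tabular}
\caption{Critical size of $\max_A\sup|f_A|$ as $d\to\infty$}
\end{table}

A set of exponentially small measure is not negligible in statistical mechanics, because it has finite entropy per site. The ergodic hypothesis for an infinite system states that every translation invariant stationary measure with finite relative entropy per site is a mixture of Gibbs states. It is the key input in the derivation of hydrodynamic equations, and it has been established for systems with added noise (\cite{OVY,FFL}). For the deterministic rotators it is false.

\begin{Theorem}\label{T4}
Consider the flow of \eqref{rot} on $\Z^\nu$, with any $\eps>0$. For every large $R$ there exists a probability measure $\mu$ on $(\T\times[-R,R])^{\Z^\nu}$, invariant under the flow and under lattice translations, such that
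\begin{itemize}
\item its marginal on every finite cube $Q\subset\Z^\nu$ has relative entropy at most $|Q|$ with respect to normalized Lebesgue measure;
\item on every orbit in its support, each $p_x(t)$ is almost periodic.
\end{itemize}
In particular $\mu$ has finite entropy per site relative to the Gibbs states, and is not a mixture of them.
\end{Theorem}

We do not know whether Theorem \ref{T1} holds with $C\sqrt\eps$ in place of $\eps^\alpha$, nor what the best $\kappa$ is. Theorems \ref{T2} and \ref{T3} say nothing about tori which are not graphs.

The difficulty in Theorem \ref{T1} is that a site belongs to exponentially many Fourier modes of order $n$. The smallest divisors are then exponentially small in $n$, and the usual iteration loses a fixed amount of decay at every step. We impose no arithmetic condition in advance. Instead, we measure Fourier coefficients in $\ell^s$ with a small $s$, and choose the frequency vector through nested cubes. In a random subcube, the resonant modes carry a small share $t$ of the sum of $s$-th powers. This gains a factor $t^{1/s}$ in the norm with no loss of decay. The Lov\'asz local lemma provides subcubes where this happens at all sites at once.

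Several ingredients are borrowed. Fractional powers were introduced in localization theory by Aizenman and Molchanov \cite{AM}. They appear in the KAM schemes for disordered quantum spin chains of Imbrie \cite{I} and of De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP}. The latter work obtains a non-resonant set whose probability decays with a small exponential rate, and it is the closest analogue of Theorem \ref{T1} that we know. The algebra of our Newton step is that of the parameterization method \cite{LGJV}. Theorem \ref{T2} adapts Herman's trace criterion (\cite{H2}, see \cite[Section 3]{W1}), and Theorem \ref{T3} uses conjugate points as in MacKay \cite{M}.

The paper is organized as follows. Section 2 deals with persistence (Theorems \ref{T1} and \ref{T4}). Section 3, which is independent of it, deals with destruction (Theorems \ref{T2} and \ref{T3}).

\section{Persistence of Lagrangian tori}

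Throughout this section
\[
\eta=\frac13\Big(\frac12-\alpha\Big),\qquad s=\frac{\eta}{100}.
\]
The constants $C$, and all smallness thresholds, depend only on $\nu,J,h,\sigma,\alpha$. Decreasing $\sigma$, we assume that $\sigma\le1$ and that $h$ is holomorphic and bounded on the $\sigma$-neighbourhood of $J$.

\subsection{Preliminaries}

\paragraph{Frequencies.}
We give $\R^\Lambda$ the maximum norm and write $|k|=\sum|k_x|$ for $k\in\Z^\Lambda$. A cube is a product of compact intervals of equal length. The maps $h'$ and $P=(h')^{-1}$ act on vectors coordinatewise. Frequencies $\omega$ range in the cube $B_0=h'(J)^\Lambda$. Let $m$ be the image of Lebesgue measure on $J^\Lambda$ under $h'$. It is a product measure whose factors have densities between $1/C$ and $C$.

For a cube $B\subset B_0$, $0<\lambda\le1$ and $c\in C^2(B,\mathbb C)$, let
\[
|c|_{B,\lambda}=\sup_B|c|+\lambda\sup_B\|dc\|+\frac{\lambda^2}{2}\sup_B\|d^2c\|,
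\]
with the multilinear norms induced by the maximum norm. This norm is submultiplicative.

\paragraph{Norms.}
We consider vectors $g=(g_x)_{x\in\Lambda}$ and matrices $X=(X_{xy})_{x,y\in\Lambda}$ whose entries are Fourier series, such as $g_x=\sum_kg_{x,k}(\omega)e^{ik\cdot\theta}$, with $\theta\in\T^\Lambda$ and $\omega\in B$. We write $\av{\cdot}$ for the mean over $\theta$, and put
\[
D=\omega\cdot\partial_\theta,\qquad (\partial g)_{xy}=\partial g_x/\partial\theta_y.
\]
Let $\ell(x,y,k)=|k|+\diam(\{x,y\}\cup\supp k)$ and $\ell(x,k)=\ell(x,x,k)$. For $0<a\le\sigma/4$, define
\begin{align*}
\|g\|_{B,\lambda,a}^s&=\max_x\sum_k\big(|g_{x,k}|_{B,\lambda}\,e^{a\ell(x,k)}\big)^s,\\
\|X\|_{B,\lambda,a}^s&=\max_{X'\in\{X,X^t\}}\max_x\sum_{y,k}\big(|X'_{xy,k}|_{B,\lambda}\,e^{a\ell(x,y,k)}\big)^s.
\end{align*}
For a pair of vectors or a block matrix we take the maximum over the blocks. Indices are omitted when they do not change. These quantities increase with $B,\lambda,a$, and taking the mean does not increase them. We call them norms, although only $\|\cdot\|^s$ is subadditive. It defines a complete metric, and $\|g+g'\|\le C(\|g\|+\|g'\|)$. Since $\sum|c_k|\le(\sum|c_k|^s)^{1/s}$, we have
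\begin{equation}\label{point}
|g_x(\theta,\cdot)|_{B,\lambda}\le\|g\|,\qquad\sum_y|X_{xy}(\theta,\cdot)|_{B,\lambda}\le\|X\|\qquad\text{if }|\mathrm{Im}\,\theta|\le a.
\end{equation}

\begin{Lemma}\label{alg}
We have $\|XX'\|\le\|X\|\,\|X'\|$ and $\|Xg\|\le\|X\|\,\|g\|$. If $\|X\|^s\le\frac12$, then $\|(\Id+X)^{-1}-\Id\|\le C\|X\|$. For $0<\tau<a$,
\[
\|\partial g\|_{B,\lambda,a-\tau}\le C\tau^{-1-\nu/s}\|g\|_{B,\lambda,a}.
\]
\end{Lemma}

\begin{proof}
The diameter of a union of two intersecting sets is at most the sum of their diameters. Hence $\ell(x,z,k+k')\le\ell(x,y,k)+\ell(y,z,k')$, which gives the product estimates. The inverse is given by the Neumann series. If $k_y\ne0$, then $\ell(x,y,k)=\ell(x,k)\ge|k_y|+\dist(x,y)$. Therefore
\[
\sum_k\big(|k_y|\,|g_{x,k}|_{B,\lambda}\,e^{(a-\tau)\ell(x,y,k)}\big)^s\le\tau^{-s}e^{-s\tau\dist(x,y)}\|g\|_{B,\lambda,a}^s.
\]
By the growth assumption on $\Lambda$, the sum of $e^{-s\tau\dist(x,y)}$ over $x$, or over $y$, is at most $C\tau^{-\nu}$.
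\end{proof}

\paragraph{Composition.}
To a real pair of vectors $w=(u,v)$ we associate the family of parameterized tori
\[
K_w(\theta,\omega)=\big(\theta+u(\theta,\omega),\,P(\omega)+v(\theta,\omega)\big).
\]

\begin{Lemma}\label{comp}
There exist $\kappa,r_0>0$ such that, for every $f$ as in \eqref{ham} and $\|w\|,\|w'\|\le r_0$,
\begin{align*}
\|\nabla f(K_w)\|+\|\nabla^2f(K_w)\|&\le C|f|_\kappa,\\
\|\nabla^2f(K_w)-\nabla^2f(K_0)\|&\le C|f|_\kappa\|w\|,\\
\|\nabla f(K_{w+w'})-\nabla f(K_w)-\nabla^2f(K_w)w'\|&\le C|f|_\kappa\|w'\|^2.
\end{align*}
\end{Lemma}

\begin{proof}
Let $|A|=n$ and let $\phi$ be a first or second partial derivative of $f_A$. For small $r_0$, by \eqref{point}, we have the Taylor--Fourier expansion
\[
\phi(K_w)=\sum_{\beta\in\N_0^{2n}}\ \sum_{j\in\Z^A}\phi_{\beta,j}(\omega)\,e^{ij\cdot\theta}\,w^\beta,
\]
where $w^\beta$ is a product of $|\beta|$ factors $u_y$ or $v_y$ with $y\in A$. Cauchy's estimates give
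\[
|\phi_{\beta,j}|_{B_0,1}\le|f|_\kappa\,e^{-\kappa n}\,C^{n+|\beta|}\,e^{-\sigma|j|/2},
\]
with $C$ independent of $\kappa$. If the factors of $w^\beta$ sit at the sites $y_i$ and contribute the modes $k_i$, then for $x,y\in A$
\[
\ell\Big(x,y,\,j+\sum k_i\Big)\le n+|j|+\sum\ell(y_i,k_i).
\]
Fix $r_0$ with $(Cr_0)^s\le\frac14$. Since $a\le\sigma/4$, the contribution of $\phi(K_w)$ to a sum defining $\|\cdot\|^s$ is at most
\[
\sum_{\beta,j}\big(|f|_\kappa\,e^{-\kappa n}e^{an}C^{n+|\beta|}e^{-\sigma|j|/4}r_0^{|\beta|}\big)^s\le|f|_\kappa^s\,e^{-s\kappa n}C_1^n,
\]
with $C_1$ independent of $\kappa$. The set $A$ contributes to at most $n$ entries of a row or column. The degrees in $\Lambda$ are bounded, so at most $C^n$ connected sets of size $n$ contain a given site. For $\kappa$ large the sum over $n$ converges, which proves the first estimate.

For the second, omit $\beta=0$ and extract a factor $\|w\|/r_0$. For the third, the part of $(w+w')^\beta$ of degree at least two in $w'$ is a sum of at most $2^{|\beta|}$ monomials, each of which yields a factor $(\|w'\|/r_0)^2$. As $2(Cr_0)^s\le\frac12$, the sum over $\beta$ is still at most $4^n$.
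\end{proof}

From now on $\kappa$ is fixed and $|f|_\kappa\le\eps$. The lemma also applies to $H_0$, for which $|H_0|_\kappa\le C$. Let $\Gamma$ be the diagonal matrix with entries $h''(P(\omega_x))$. Then $\|\Gamma^{\pm1}\|\le C$.

\paragraph{The invariance equation.}
Let $X_H=(H_p,-H_q)$. The error of $w$ is $E=E(w)=DK_w-X_H(K_w)$, with components
\[
E_1=\omega+Du-H_p(K_w),\qquad E_2=Dv+H_q(K_w).
\]
We set
\[
M=\Id+\partial u,\quad Y=\partial v,\quad\Omega=M^tY-Y^tM,\quad e=M^tE_2-Y^tE_1,
\]
and, when $M$ is invertible,
\[
T=\begin{pmatrix}M\\Y\end{pmatrix},\qquad U=\begin{pmatrix}0\\M^{-t}\end{pmatrix},\qquad G=M^{-1}H_{pp}(K_w)M^{-t}.
\]

\begin{Lemma}\label{ident}
We have $\av e=0$, $\av\Omega=0$ and $D\Omega=Z-Z^t$, where $Z=(\partial E_1)^tY+M^t\partial E_2$. If $w'=T\xi+U\zeta$ and $g=G\zeta-M^{-1}E_1$, then
\begin{equation}\label{lin}
\begin{split}
E+Dw'-dX_H(K_w)w'={}&T(D\xi-g)+U(D\zeta+e)\\
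&+U\big(\Omega g-(\partial E_1)^tM^{-t}\zeta\big)+(\partial E)\xi.
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
We have
\[
e=\nabla_\theta\big(H(K_w)-\omega\cdot v\big)+Dv+(\partial u)^tDv-(\partial v)^tDu.
\]
Integration by parts gives $\av e=0$, and likewise $\av\Omega=0$. Differentiating $E$ in $\theta$ gives $(D-dX_H)T=\partial E$, that is,
\[
DM=H_{pq}M+H_{pp}Y+\partial E_1,\qquad DY=-H_{qq}M-H_{pq}^tY+\partial E_2.
\]
Hence $D(M^tY)=Y^tH_{pp}Y-M^tH_{qq}M+Z$, and the formula for $D\Omega$ follows. Using $D(M^{-t})=-M^{-t}(DM)^tM^{-t}$ and $Y^tM=M^tY-\Omega$, we find
\[
(D-dX_H)U=-TG+U\big(\Omega G-(\partial E_1)^tM^{-t}\big).
\]
Finally $E=TM^{-1}E_1+U(e-\Omega M^{-1}E_1)$. These identities add up to \eqref{lin}.
\end{proof}

\subsection{A selection lemma}

Fix a smooth even function $\chi$ supported in $[-1,1]$ and equal to $1$ near $0$. For $\delta>0$ and $N\in\N$, let $\cR$ multiply the $k$-th Fourier coefficient by
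\[
\frac{1-\chi(k\cdot\omega/\delta)}{i\,k\cdot\omega}\quad\text{if }0<|k|\le N,
\]
and by $0$ otherwise. The remainder
\[
\cS g=g-\av g-D\cR g
\]
multiplies the $k$-th coefficient by $0$ if $k=0$, by $\chi(k\cdot\omega/\delta)$ if $0<|k|\le N$, and by $1$ if $|k|>N$. Both operators preserve real functions and commute with $D$. If $\lambda N\le\delta$, their multipliers have $|\cdot|_{B,\lambda}$-norm at most $C/\delta$ and $C$ respectively. In particular
\begin{equation}\label{Rbound}
\|\cR g\|\le C\delta^{-1}\|g\|.
\end{equation}

We use the Lov\'asz local lemma in the following form (\cite[Lemma 5.1.1]{AS}). Suppose that each of $d$ events is independent of the family of all the others, with at most $n$ exceptions, and has probability at most $z(1-z)^n$, where $0<z<1$. Then with probability at least $(1-z)^d$ none of them occurs.

\begin{Lemma}\label{select}
There is a constant $C_0$ with the following property. Let $B^\circ\subset B\subset B_0$ be cubes, and let $\rho$ be the side of $B^\circ$. Let $\lambda N\le\delta$, $0<\tau<a$ and $t>0$, and assume that
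\[
z:=\frac{C_0\delta}{\rho t}\le\frac1{2(4N+1)^\nu}.
\]
Given at most three vectors or matrices on $B$, there is a Borel set $\cG\subset B^\circ$ with $m(\cG)\ge(1-z)^dm(B^\circ)$ such that each given function $g$ satisfies
\[
\|\cS g\|_{B',\lambda,a-\tau}\le C\big(t^{1/s}+e^{-\tau N}\big)\|g\|_{B,\lambda,a}
\]
for every cube $B'\subset B$ contained in a closed ball of radius $2\delta/N$ with centre in $\cG$.
\end{Lemma}

\begin{proof}
Normalize the given functions to have norm $1$. For a site $x$, consider the sums with first index $x$ in the definition of their norms. There are at most six such sums. For $k\neq0$, let $c_{x,k}$ be the total of their terms with mode $k$ and with $\ell\le N$. These numbers do not depend on $\omega$, and $\sum_kc_{x,k}\le6$. Put
\[
Z_x(\omega)=\sum_{k:\ |k\cdot\omega|\le3\delta}c_{x,k}.
\]
Choose $\omega\in B^\circ$ at random according to $m$. Its coordinates are independent. Conditioning on all of them except one with $k_y\ne0$, we see that $|k\cdot\omega|\le3\delta$ has probability at most $C\delta/\rho$. By Markov's inequality, the event $Z_x>t$ has probability at most $z/2$, for a suitable $C_0$.

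This event depends only on the $\omega_y$ with $\dist(x,y)\le N$. So we may take $n=(4N+1)^\nu$ in the local lemma, and $(1-z)^n\ge\frac12$. Thus $\cG=\{\omega\in B^\circ:Z_x(\omega)\le t\text{ for all }x\}$ has the stated measure.

Let $B'$ lie in the ball of radius $2\delta/N$ about $\omega^*\in\cG$. In a sum defining $\|\cS g\|^s_{B',\lambda,a-\tau}$, the terms with $\ell>N$ contribute at most $Ce^{-s\tau N}$. A term with $\ell\le N$ vanishes unless $k\neq0$ and $|k\cdot\omega|\le\delta$ somewhere on $B'$, in which case $|k\cdot\omega^*|\le3\delta$. These terms contribute at most $CZ_x(\omega^*)\le Ct$.
\end{proof}

\subsection{An iteration lemma}

\begin{Lemma}\label{iter}
There exist $r_1,\rho_*>0$ with the following property. Let $\eps\le r_1$, let $B\subset B_0$ be a cube of side $\rho\le\rho_*$, and let $\sigma/16\le a\le\sigma/4$. Suppose that $w$ is real and that, in the norm $\|\cdot\|_{B,\rho,a}$,
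\[
\|w\|,\ \|\partial w\|\le r_1,\qquad\|E(w)\|\le\rho^{12}.
\]
Then there exist a real $w'$ and a finite family of cubes $B_+\subset B$ such that
\begin{itemize}
\item[(i)] their side $\rho_+$ depends only on $\rho$ and lies in $[\frac13\rho^{3/2},\rho^{3/2}]$, and they are at distance at least $\rho^3$ from each other and from $\partial B$;
\item[(ii)] their total measure is at least $\exp(-\rho^{1/11}d)\,m(B)$;
\item[(iii)] in each norm $\|\cdot\|_{B_+,\rho_+,a-\tau}$, where $\tau=1/\log(1/\rho)$,
\[
\|w'\|,\ \|\partial w'\|\le\rho^9,\qquad\|E(w+w')\|\le\rho_+^{12}.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
Put
\[
\delta=\rho^{6/5},\quad t=\rho^{1/10},\quad N=\lceil\log^3(1/\rho)\rceil,\quad n=\lceil\rho^{-1/2}\rceil,\quad\rho_+=(1-\rho)\rho/n.
\]
For small $\rho$ we have $\rho_+\le\rho/n\le\delta/N$.

\emph{Step 1: the correction.} We work on the whole cube $B$, in the norm $\|\cdot\|_{B,\rho_+,a}$. By Lemmas \ref{alg} and \ref{comp}, $\|M^{-1}-\Id\|$ and $\|G-\Gamma\|$ are at most $Cr_1$. For small $r_1$ the matrices $T,U,G,\Omega$ and $\av G^{-1}$ therefore have norm at most $C$. Define
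\begin{gather*}
\zeta=-\cR e+\av G^{-1}\av{G\cR e+M^{-1}E_1},\qquad g=G\zeta-M^{-1}E_1,\\
\xi=\cR g,\qquad w'=T\xi+U\zeta.
\end{gather*}
Then $\av g=0$. Since also $\av e=0$,
\begin{equation}\label{rest}
D\xi-g=-\cS g,\qquad D\zeta+e=\cS e.
\end{equation}
By \eqref{Rbound},
\begin{equation}\label{sizes}
\|e\|\le C\rho^{12},\qquad\|\zeta\|,\|g\|\le C\rho^{10.8},\qquad\|\xi\|,\|w'\|\le C\rho^{9.6}.
\end{equation}
The loss in Lemma \ref{alg} is a power of $\log(1/\rho)$. So, with $a-\tau$ in place of $a$, we have $\|w'\|,\|\partial w'\|\le\rho^9$ and $\|\partial E\|\le\rho^{11.5}$.

\emph{Step 2: the subcubes.} Apply Lemma \ref{select} to $e$, $g$ and $\Omega$, with $B^\circ=B$ and $\lambda=\rho_+$. Here $z=C_0\rho^{1/10}$, so its hypothesis holds for small $\rho$. Divide $B$ into $n^d$ equal cells. In every cell which meets $\cG$, take the concentric cube $B_+$ of side $\rho_+$. It is at distance $\rho^2/2n\ge\rho^3$ from the boundary of the cell, which gives (i). The total measure of these cubes is at least $(1-C\rho)^d(1-z)^dm(B)$, which gives (ii).

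\emph{Step 3: the new error.} We now use the norm $\|\cdot\|_{B_+,\rho_+,a-\tau}$. Since $t^{1/s}\le\rho^{10}$ and $e^{-\tau N}\le\rho^{10}$, Lemma \ref{select} gives
\[
\|\cS e\|,\ \|\cS g\|\le C\rho^{20},\qquad\|\cS\Omega\|\le C\rho^{10}.
\]
By Lemma \ref{ident}, $\Omega=\cR(Z-Z^t)+\cS\Omega$, whence $\|\Omega\|\le C\rho^{10}$. Together with \eqref{rest} and \eqref{sizes}, this bounds every term on the right of \eqref{lin} by $C\rho^{20}$. By Lemma \ref{comp}, $E(w+w')$ differs from the left side of \eqref{lin} by at most $C\|w'\|^2\le C\rho^{19.2}$. Hence $\|E(w+w')\|\le\rho^{19}\le\rho_+^{12}$ for small $\rho$.
\end{proof}

\subsection{Construction of the initial approximation}

In the rest of Section 2,
\[
\delta=\eps^{1/2-\eta},\qquad N=\lceil\log^3(1/\eps)\rceil,\qquad\lambda=\delta/N.
\]
Let $J^\circ$ be the interval obtained by removing a length $\delta$ from each end of $J$. Divide $B_0$ into equal cubes of side $\rho_1\in[\frac12\eps^6,\eps^6]$, the \emph{cubes of the first generation}.

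\begin{Lemma}\label{init}
For small $\eps$ there exist a real $w_1=(u,v)$ on $B_0$ and a Borel set $\cG\subset h'(J^\circ)^\Lambda$ such that
\begin{itemize}
\item[(i)] $\|u\|,\|\partial u\|\le\eps^\eta$ and $\|v\|,\|\partial v\|\le\lambda\eps^\eta$ in the norm $\|\cdot\|_{B_0,\lambda,\sigma/8}$;
\item[(ii)] $m(\cG)\ge\exp(-C\eps^{1/2-2\eta}d)\,m(B_0)$;
\item[(iii)] $\|E(w_1)\|_{B,\rho_1,\sigma/8}\le\rho_1^{12}$ for every cube $B$ of the first generation at distance at most $\lambda$ from some point of $\cG$.
\end{itemize}
\end{Lemma}

\begin{proof}
Write $E_1=Du-\Gamma v-F_1$ and $E_2=Dv-F_2$, where
\[
F_1(w)=h'(P(\omega)+v)-\omega-\Gamma v+f_p(K_w),\qquad F_2(w)=-f_q(K_w).
\]
Consider the map $w\mapsto(\tilde u,\tilde v)$ given by
\[
\tilde v=\cR F_2(w)-\Gamma^{-1}\av{F_1(w)},\qquad\tilde u=\cR\big(\Gamma\tilde v+F_1(w)\big).
\]
We use the norm $\|\cdot\|_{B_0,\lambda,\sigma/4}$ and put $\|w\|_*=\max(\|u\|,\|v\|/\delta)$. On the ball $\|w\|_*\le\eps^\eta$ we have $\|v\|\le\sqrt\eps$. Apply Lemma \ref{comp} to $f$, and to $H_0$ with the $u$-components set to zero. On this ball it gives, for $F=(F_1,F_2)$,
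\[
\|F(w)\|\le C\eps,\qquad\|F(w)-F(\hat w)\|\le C\sqrt\eps\,\delta\,\|w-\hat w\|_*.
\]
The pair $(\tilde u,\tilde v)$ is linear in $F$, and $\|(\tilde u,\tilde v)\|_*\le C\delta^{-2}\|F\|$ by \eqref{Rbound}. So our map takes values in the ball of radius $C\eps^{2\eta}$ and has Lipschitz constant $C\eps^\eta$. It has a real fixed point $w_1$, and (i) follows from Lemma \ref{alg}.

At the fixed point, $g=\Gamma v+F_1$ has mean zero, and
\[
E_1=-\cS g,\qquad E_2=-\cS F_2-\av{F_2}.
\]
Since $\av e=0$ and $\av M=\Id$, we have $\av{F_2}=\av{Y^t\cS g-M^t\cS F_2}$. Therefore $\|E\|\le C(\|\cS g\|+\|\cS F_2\|)$ in every norm $\|\cdot\|_{B,\lambda,\sigma/8}$.

Apply Lemma \ref{select} to $g$ and $F_2$ on $B_0$, with $B^\circ=h'(J^\circ)^\Lambda$, $t=\eps^\eta$ and $\tau=\sigma/8$. Then $z\le C\eps^{1/2-2\eta}$ and $m(B^\circ)\ge(1-C\delta)^dm(B_0)$, which gives (ii). A cube as in (iii) lies in a ball of radius $2\lambda$ with centre in $\cG$. On it, $\|E\|\le C(\eps^{100}+e^{-\sigma N/8})\le\rho_1^{12}$. As $\rho_1\le\lambda$, this proves (iii).
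\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\paragraph{Construction of the tori.}
Call \emph{good} the cubes in Lemma \ref{init}(iii). Starting from $w_1$ and $a_1=\sigma/8$, apply Lemma \ref{iter} in each good cube, then in each of the resulting cubes, and so on. In generation $j$ we obtain cubes of side $\rho_j$, each carrying a function $w_j$, and $w_{j+1}=w_j+w_j'$.

Since $\rho_{j+1}\le\rho_j^{3/2}$, for small $\eps$ we have
\[
\sum_j\frac1{\log(1/\rho_j)}\le\frac\sigma{16},\qquad\eps^{\eta s}+\sum_j\rho_j^{9s}\le r_1^s,\qquad\sum_j\rho_j^{1/11}\le\sqrt\eps.
\]
The first two inequalities show that the hypotheses of Lemma \ref{iter} hold at every step. Let $\cC$ be the compact set of points which belong to a retained cube of every generation. By the third inequality,
\begin{equation}\label{cantor}
m(\cC\cap B)\ge e^{-\sqrt\eps\,d}\,m(B)\qquad\text{for every good cube }B.
\end{equation}

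For $\omega\in\cC$, the series $W=\sum_jw_j'$ converges uniformly for $|\mathrm{Im}\,\theta|\le\sigma/16$, and $w=w_1+W$ satisfies $E(w)=0$. Thus $K_w(\cdot,\omega)$ maps the linear flow with frequency $\omega$ to the flow of $H$. By \eqref{point}, the derivative of its first component is within $\frac12$ of the identity in operator norm, so its image is an analytic graph. The image lies in $\T^\Lambda\times J^\Lambda$, because its momenta are within $C\lambda\le\delta$ of $(J^\circ)^\Lambda$.

If $\omega$ is Diophantine, then $D\Omega=0$ and $\av\Omega=0$ give $\Omega=0$. So the graph is Lagrangian, and it is a KAM torus. We also record that $w=(u,v)$ satisfies
\begin{equation}\label{decay}
\sum_k|v_{x,k}(\omega)|\,e^{\sigma\ell(x,k)/16}\le C\qquad(x\in\Lambda,\ \omega\in\cC).
\end{equation}

\paragraph{Dependence on the frequency.}
We claim that $W$ is Lipschitz on $\T^\Lambda\times\cC$ with constant $C\rho_1^6$, for the maximum norms. In $\theta$ this follows from $\|\partial w_j'\|\le\rho_j^9$. Let $\omega\ne\hat\omega$ belong to $\cC$, and let $j\ge1$ be the least index for which they lie in different cubes of generation $j+1$. Then $|\omega-\hat\omega|\ge\rho_j^3$ by Lemma \ref{iter}(i). For $i<j$ they lie in one cube of generation $i+1$, on which $w_i'$ has Lipschitz constant at most $\rho_i^9/\rho_{i+1}$. Hence
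\[
|W(\theta,\omega)-W(\theta,\hat\omega)|\le\sum_{i<j}\frac{\rho_i^9}{\rho_{i+1}}\,|\omega-\hat\omega|+2\sum_{i\ge j}\rho_i^9\le C\rho_1^6\,|\omega-\hat\omega|.
\]

\paragraph{Estimate of the volume.}
For $I\in J^\Lambda$ put $\Psi_1(\theta,I)=K_{w_1}(\theta,h'(I))$. For $I\in P(\cC)$ put $\Psi(\theta,I)=K_w(\theta,h'(I))$. We use the norm $\max(|\theta|,|I|/\lambda)$ on $\R^\Lambda\times\R^\Lambda$. By Lemma \ref{init}(i) and \eqref{point}, for small $\eps$,
\begin{equation}\label{jac}
\|d\Psi_1-\Id\|\le\frac12,\qquad\|d\Psi_1(\theta,I)-d\Psi_1(\theta,\hat I)\|\le|I-\hat I|/\lambda.
\end{equation}
In particular $\Psi_1$ is injective, and its inverse has Lipschitz constant at most $2$. We make three comparisons.

First, let $q\in\R^\Lambda$ and $p\in P(\cG)$. The map $y\mapsto y+(q,p)-\Psi_1(y)$ is a contraction of $\R^\Lambda\times J^\Lambda$ into itself. Its fixed point $(\theta,I)$ satisfies $|I-p|\le\lambda\eps^\eta$, so $h'(I)$ lies in a good cube. Therefore
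\[
\sum_{B\text{ good}}\vol\Psi_1\big(\T^\Lambda\times P(B)\big)\ge(2\pi)^d\,m(\cG).
\]

Second, for a matrix $X$ of size $2d$ with operator norm less than $1$, we have $|\det(\Id+X)|\ge(1-\|X\|)^{2d}$, as one sees from its eigenvalues. By \eqref{jac}, the Jacobians of $\Psi_1$ at $(\theta,I)$ and $(\theta,\hat I)$ thus have ratio at least $(1-\eps)^{2d}$ when $I,\hat I\in P(B)$ and $B$ is good. With \eqref{cantor}, this gives
\[
\vol\Psi_1\big(\T^\Lambda\times P(\cC)\big)\ge(1-\eps)^{2d}e^{-\sqrt\eps\,d}(2\pi)^d\,m(\cG).
\]

Third, $\Psi-\Psi_1$ has Lipschitz constant at most $C\rho_1^6/\lambda\le\eps/2$. So $\Psi\circ\Psi_1^{-1}$ multiplies distances by at least $1-\eps$. Lebesgue measure is a multiple of the $2d$-dimensional Hausdorff measure of our norm, so this map multiplies volumes by at least $(1-\eps)^{2d}$.

Combining these with Lemma \ref{init}(ii) and $\frac12-2\eta=\alpha+\eta$, we obtain for small $\eps$
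\[
\frac{\vol\Psi(\T^\Lambda\times P(\cC))}{\vol(\T^\Lambda\times J^\Lambda)}\ge(1-\eps)^{4d}\exp\big(-\sqrt\eps\,d-C\eps^{\alpha+\eta}d\big)\ge\exp(-\eps^\alpha d).
\]
Since $\Psi$ is Lipschitz, discarding the non-Diophantine frequencies does not change this volume. This proves Theorem \ref{T1}. \qed

\subsection{Proof of Theorem \ref{T4}}

Dividing the momenta by $R$ and rescaling time replaces $\eps$ by $\eps/R^2$. So we may assume that $R=1$ and that $\eps$ is small. Take $J=[-1,1]$ and $\Lambda=(\Z/n\Z)^\nu$ with $n\ge3$. Let $\mathcal K_n$ be the union of the lattice translates of the compact invariant set $\Psi(\T^\Lambda\times P(\cC))$, and let $\mu_n$ be normalized Lebesgue measure on $\mathcal K_n$.

The measure $\mu_n$ is invariant under translations and, by Liouville's theorem, under the flow. Since $\mathcal K_n$ has relative volume at least $\exp(-n^\nu)$, the entropy of $\mu_n$ relative to normalized Lebesgue measure on $(\T\times J)^\Lambda$ is at most $n^\nu$. Entropy relative to a product measure is superadditive. Hence the marginal of $\mu_n$ on a cube with $l^\nu$ sites has relative entropy at most $n^\nu/\lfloor n/l\rfloor^\nu$.

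Regard $\mu_n$ as a measure on the $n$-periodic configurations in the compact space $(\T\times J)^{\Z^\nu}$, and let $\mu$ be a weak limit point. The vector field of the infinite system is Lipschitz for the norm $\sum_x2^{-|x|}(|q_x|+|p_x|)$. Its time-$t$ maps are therefore continuous on this space for the product topology, and $\mu$ inherits both invariances. The entropy bound passes to $\mu$ by lower semicontinuity.

By \eqref{decay}, for every $\gamma>0$ and every orbit in $\mathcal K_n$, the function $p_x(t)$ is uniformly within $\gamma$ of a trigonometric sum whose length, amplitudes and frequencies are bounded independently of $n$. This property passes to pointwise limits. So $p_x(t)$ is almost periodic on the support of $\mu$.

In a Gibbs state the momenta are independent Gaussians with a common law, and the marginal density on $(\T\times J)^Q$ is at least $e^{-C|Q|}$, with $C$ depending on the state. Thus $\mu$ has finite entropy per site relative to it. Every Gibbs state gives measure zero to $(\T\times J)^{\Z^\nu}$, so $\mu$ is not a mixture of Gibbs states. \qed

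\section{Destruction of Lagrangian tori}

\subsection{A criterion}

Let $H=\frac12\sum p_x^2+V(q)$, with Lagrangian $L=\frac12\sum\dot q_x^2-V(q)$. Every orbit on a Lagrangian torus minimizes the action (see \cite{H1}). Indeed, at almost every point the tangent space of the torus is Lagrangian and contains $X_H$, so $H$ equals a constant $E_0$ on the torus. Then $L\ge(c+\nabla S(q))\cdot\dot q-E_0$ everywhere, with equality along the orbits on the torus. The second variation along such an orbit is therefore non-negative:
\begin{equation}\label{second}
\int\nabla^2V(q(t))(\xi,\xi)\,dt\le\int\sum_x\dot\xi_x^2\,dt
\end{equation}
for every Lipschitz $\xi:\R\to\R^d$ with compact support. Below, $\mathbf e_x$ denotes the standard basis of $\R^d$.

\subsection{Destruction of all Lagrangian tori}

\paragraph{Construction of the potential.}
Let $R=\max_{p\in J}|p|$, $b=e^{-2\sigma-1}$ and $n=\lfloor bd\rfloor$. Put
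\[
Q(q)=\Big(\frac1d\sum_x\cos q_x\Big)^{2n},\qquad\gamma=300R^2d^2b^n.
\]
Let $V$ be the trigonometric polynomial of mean zero with $\Delta V=\gamma(Q-\av Q)$. The Fourier coefficients of $Q$ are non-negative, have sum $1$, and vanish for $|k|>2n$. Hence, on the strip of width $\sigma$ and for large $d$,
\[
|V|\le\gamma e^{2n\sigma}=300R^2d^2e^{-n}\le e^{-\kappa_*d}.
\]
The odd moments of $\cos q_x$ vanish, and its even moments are at most those of a standard Gaussian. Therefore
\[
\av Q\le(2n-1)!!\,d^{-n}\le(n/d)^n\le b^n.
\]

\paragraph{Proof of Theorem \ref{T2}.}
Suppose that there is a Lagrangian torus in $\T^d\times J^d$, and take its orbit with $q(0)=0$. Let $t_0=1/(R\sqrt{2d})$. For $|t|\le t_0$ we have $\cos q_x(t)\ge1-\frac1{4d}$ for every $x$, so $Q(q(t))\ge\frac12$.

Put $t_1=t_0/(8b^n)$, which exceeds $2t_0$ for large $d$, and $\phi(t)=\max(1-|t|/t_1,0)$. Apply \eqref{second} to $\xi=\phi\,\mathbf e_x$ and sum over $x$. Since $Q\ge0$, we get
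\[
\gamma\Big(\frac{t_0}4-b^nt_1\Big)\le\int\Delta V(q(t))\,\phi^2\,dt\le\frac{2d}{t_1}.
\]
This reads $\gamma\le256R^2d^2b^n$, contrary to the choice of $\gamma$. \qed

\subsection{Destruction of most Lagrangian tori}

Here $H$ is given by \eqref{rot}, and constants depend only on $\nu$ and $J$. For an edge $\{x,y\}$ and a constant $c_1>0$, let $\mathcal E_{xy}\subset\T^\Lambda\times J^\Lambda$ be the set where
\[
\dist_\T(q_x,q_y)\le c_1,\qquad|p_x-p_y|\le c_1\sqrt\eps,
\]
and $|p_z-p_{z'}|\ge\eps^{1/4}$ for every other edge $\{z,z'\}$ which meets $\{x,y\}$.

\begin{Lemma}\label{trap}
If $c_1$ and $\eps$ are small, no Lagrangian torus meets $\mathcal E_{xy}$.
\end{Lemma}

\begin{proof}
Follow an orbit starting in $\mathcal E_{xy}$, using the time $\tau=\sqrt\eps\,t\in[0,\pi]$. In this time all accelerations are bounded by $C$. For each of the other edges meeting $\{x,y\}$, the angle $\psi=q_z-q_{z'}$ therefore satisfies $|\psi'|\ge\frac12\eps^{-1/4}$ and $|\psi''|\le C$. Integration by parts gives
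\begin{equation}\label{osc}
\Big|\int_0^\tau e^{i\psi}\Big|\le C\eps^{1/4}\qquad(0\le\tau\le\pi).
\end{equation}
By the equations of motion and \eqref{osc}, the angle $\varphi=q_x-q_y$, lifted so that $|\varphi(0)|\le c_1$, satisfies
\[
\varphi'(\tau)=\varphi'(0)-2\int_0^\tau\sin\varphi+O(\eps^{1/4}),\qquad|\varphi'(0)|\le c_1.
\]
Gronwall's inequality yields $|\varphi|\le C(c_1+\eps^{1/4})\le\frac12$ on $[0,\pi]$.

If the orbit lay on a Lagrangian torus, we could apply \eqref{second} to $\xi=(\mathbf e_x-\mathbf e_y)\sin\tau$ on $[0,\pi]$. This would give
\[
\int_0^\pi\Big(4\cos\varphi+\sum\cos\psi\Big)\sin^2\tau\,d\tau\le\pi,
\]
where the sum is over the other edges. By \eqref{osc} and an integration by parts, the left side is at least $2\pi\cos\frac12-C\eps^{1/4}$, which exceeds $\pi$ for small $\eps$.
\end{proof}

\paragraph{Proof of Theorem \ref{T3}.}
Fix $c_1$ as in Lemma \ref{trap}, and give $\T^\Lambda\times J^\Lambda$ the uniform probability. Once $p_x$ and $p_y$ are chosen, the last condition defining $\mathcal E_{xy}$ excludes at most two intervals of length $2\eps^{1/4}$ for each neighbouring momentum. So $\mathcal E_{xy}$ has probability at least $c_2\sqrt\eps$ for small $\eps$, with a constant $c_2>0$.

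This event depends only on the sites within distance $2$ of $x$. Choose a maximal set of sites at mutual distances at least $5$, and one edge at each of them. There are at least $d/9^\nu$ such edges, and the corresponding events are independent. By Lemma \ref{trap}, the Lagrangian tori meet $\T^\Lambda\times J^\Lambda$ inside a set of probability at most
\[
(1-c_2\sqrt\eps)^{d/9^\nu}\le\exp(-c\sqrt\eps\,d).
\]
This proves Theorem \ref{T3}. \qed

\end{document}
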